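# The pressure metric on arbitrary stable families of rational maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bianchi and He proved that the pressure form defines a distance on bounded components of Misiurewicz families of polynomials. We construct this form on every stable family of rational maps and prove that it is real-analytic. For families without Lattès maps, we compute its kernel and show that it defines a distance exactly when the map to moduli space has discrete fibres. The proof rests on two further results. The geometric pressure of an arbitrary rational map is real-analytic between $0$ and the freezing point, jointly with the parameter in stable families. The marked length spectrum of a non-Lattès map is infinitesimally rigid, apart from explicit bending directions.

## 1. Introduction

Let $(f_\lambda)_{\lambda\in\Omega}$ be a holomorphic family of rational maps of degree $d\ge2$ over a connected complex manifold. Assume it is *stable*: locally the Julia sets move holomorphically, by conjugacies $h_{\lambda,\lambda'}:J_\lambda\to J_{\lambda'}$. Put

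$$P(t,\lambda)=\sup_\nu\Big(h(\nu)-t\int\log|Df_\lambda|\,d\nu\Big),\qquad \chi(\lambda)=\inf_p\frac{\log|\rho_p(\lambda)|}{\operatorname{per}(p)}.$$

Here $\nu$ runs over invariant probability measures on $J_\lambda$, and $p$ over repelling cycles, with multipliers $\rho_p$.

By Harnack's inequality, $\chi$ is continuous and is positive everywhere or nowhere on $\Omega$. Positivity is equivalent to the topological Collet–Eckmann (TCE) condition [PRS1]. Hyperbolic, subhyperbolic and Collet–Eckmann maps are TCE.

Call $\eta$ *admissible* if $0<\eta<\log d$, or if $\eta=0$ and the family is TCE. Define $\delta=\delta_\eta$ by $P(\delta(\lambda),\lambda)=\eta$. For $\eta=0$ this is the Hausdorff dimension of $J_\lambda$ (see [PR1]). Let $\nu_\lambda$ be the equilibrium state of $-\delta(\lambda)\log|Df_\lambda|$, and set

$$G_\lambda(\lambda')=\delta(\lambda')\int\log|Df_{\lambda'}|\circ h_{\lambda,\lambda'}\,d\nu_\lambda,\qquad \|v\|_G^2=\operatorname{Hess}_\lambda G_\lambda(v,v).$$

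Let $d_G$ be the associated path pseudo-distance. That these objects exist in this generality is part of our results.

### Previous results

The form goes back to Bridgeman [Br] and McMullen [Mc2]. He and Nie [HN] defined it on hyperbolic components and proved it positive definite under a condition on the multipliers. He, Lee and Park [HLP] studied its kernel for Blaschke and quasi-Blaschke products.

Beyond the hyperbolic case, Bianchi and He proved that $d_G$ is a distance on *bounded* components of *polynomial* families whose free critical points are attracted to attracting cycles. They treated parabolic families with $\eta>0$ in [BH1], and Misiurewicz families with $\eta=0$ in [BH2, Theorem 1.2]. Both papers leave non-degeneracy of the form open.

Analyticity of the dimension is due to Ruelle [Ru] for hyperbolic families. For Misiurewicz families see Skorulski–Urbański [SU] and [BH2].

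For a single map, let $t_+=\sup\{t:P(t)+t\chi>0\}$ be the freezing point. Przytycki and Rivera-Letelier [PR2] proved analyticity of $P$ and existence of equilibrium states on an interval containing $(0,t_+)$. They assume that the map is expanding away from its critical points and has arbitrarily small nice (or pleasant) couples. Dobbs [Do] proved uniqueness for all rational maps, and stated the expectation that existence always holds before the first zero of $P$.

Ji and Xie [JX] proved global rigidity theorems for the length spectrum. Gorbovickis [Go] showed that multipliers give local coordinates at generic points of moduli space. To compute the kernel of the form, we need a first-order statement at every point.

### New results

A vector $v\in T_f\mathrm{Rat}_d$ is *trivial* if $v=X\circ f-Df\cdot X$ for a holomorphic vector field $X$ on $\widehat{\mathbb C}$. The trivial vectors form the tangent space $\mathcal T_f$ to the conjugacy class.

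If $J(f)$ lies in a circle $\Gamma$, then $f$ commutes with the reflection in $\Gamma$. Let $T_f^\Gamma$ be the real tangent space to the maps with this symmetry. Define

$$\mathcal N_f=\begin{cases}\mathcal T_f+iT_f^\Gamma&\text{if }J(f)\text{ lies in a circle }\Gamma,\\ \mathcal T_f&\text{otherwise.}\end{cases}$$

The vectors in $iT^\Gamma_f$ are the analogues of the pure bending vectors of [Br].

**Theorem A.** *Let $(f_\lambda)_{\lambda\in\Omega}$ be any stable family containing no Lattès map, and let $\eta$ be admissible.*

1. *The function $\delta$ and the form $\|\cdot\|_G^2$ are well defined and real-analytic. The form is positive semi-definite.*
2. *For $v\in T_\lambda\Omega$, we have $\|v\|_G=0$ if and only if $\partial_vf_\lambda\in\mathcal N_{f_\lambda}$.*
3. *$d_G$ is a distance if and only if $\lambda\mapsto[f_\lambda]\in\mathrm{Rat}_d/\mathrm{PSL}_2(\mathbb C)$ has discrete fibres. It then induces the topology of $\Omega$.*
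4. *The function $-1/\delta$ is plurisubharmonic. Its Levi form is positive on every $v$ for which $\partial_vf_\lambda$ is not trivial.*

Lattès families must be excluded: the moduli of their multipliers are constant, and the form vanishes.

The theorem applies in charts of critically marked moduli spaces, where the fibres are finite. So (3) contains the distance theorems of [BH1, BH2]. It removes boundedness, the restriction to polynomials and, for $\eta>0$, every assumption on critical orbits.

Part (2) is new even in the setting of [BH2]. A polynomial whose Julia set is connected and lies in a circle is conjugate to $z^d$ or to a Chebyshev polynomial $\pm T_d$. The first has no critical point in its Julia set, and the second has no nontrivial stable polynomial deformation. Hence **the form of [BH2, Theorem 1.2] is positive on every vector that moves the conjugacy class to first order.**

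**Theorem B.** *For any stable family, the set*
$$\mathcal D=\{(t,\lambda):t>0,\ P(t,\lambda)+t\chi(\lambda)>0\}$$
*is open. On it, $P$ is real-analytic, $\partial_tP<0$, and $-t\log|Df_\lambda|$ has exactly one equilibrium state.*

Taking $\Omega$ to be a point gives analyticity on $(0,t_+)$ for **every** rational map, and confirms Dobbs's expectation for $t>0$.

For a repelling cycle $p$, write $\alpha_p(v)=\partial_v\log\rho_p$.

**Theorem C.** *Let $f$ be a rational map of degree $d\geq 2$ that is not a Lattès map, and let $v\in T_f\mathrm{Rat}_d$.*

*(a) If $\alpha_p(v)=0$ for all but finitely many repelling cycles, then $v$ is trivial.*

*(b) If $K\in\mathbb R$ and $\operatorname{Re}\alpha_p(v)=K\log|\rho_p|$ for all but finitely many repelling cycles, then $K=0$ and $v\in\mathcal N_f$. Conversely, $\operatorname{Re}\alpha_p(v)=0$ for all $v\in\mathcal N_f$ and all $p$.*

**Sources of the methods.** Requiring a Markov property only for selected inverse branches is an idea of Dobbs [Do]. Lemma 3.3 adapts Rivera-Letelier's construction of nice sets [RL]. Lemma 2.2 is a version of the count of bad pull-backs in [PR1]. Proposition 3.4 is in the spirit of mean porosity [KR]. The two-variable pressure is used as in [PR2]. Section 5 is an infinitesimal version of the homoclinic method of [EvS, JX].

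## 2. Preliminaries

Fix a rational map $f$ with Julia set $J$. Distances and $|Df|$ are spherical. Let $\mathrm{PC}=\bigcup_{n\ge1}f^n(\mathrm{Crit}\,f)$, without taking the closure. Only finitely many cycles meet $\mathrm{PC}$.

A *branch* of length $|g|=n\ge0$ on a simply connected domain $W$ is a holomorphic map $g$ with $f^n\circ g=\mathrm{id}_W$. Its image is a component of $f^{-n}(W)$. Distinct branches of the same length have disjoint images.

We use the following known facts.

**(E)** For each $s>0$ there is $M$ such that $f^n(B(y,s)\cap J)=J$ for all $y\in J$ and $n\ge M$. In particular, $\operatorname{diam}f^n(B(y,s))$ is bounded below, uniformly in $y\in J$ and $n\ge0$.

**(K)** (Koebe.) There is $0<r_0<\frac12\operatorname{diam}J$, locally uniform in a stable family, with the following property. If $r\le r_0$, $0<\kappa<1$ and $g$ is a branch on $B(x,r)$, then $g$ has bounded distortion on $B(x,\kappa r)$, and $g(B(x,\kappa r))\supset B(g(x),cr|Dg(x)|)$. The constants do not depend on $g$, $x$ or $r$.

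**(P)** [PRS2, Theorem A] For $t>0$, $P(t)$ is the supremum of the topological pressures of $-t\log|Df|$ on compact invariant uniformly expanding subsets of $J$. There is a *conformal* probability measure $m$ with support $J$: it satisfies $m(f(Y))=\int_Ye^{P(t)}|Df|^t\,dm$ whenever $f$ is injective on the Borel set $Y$.

**(U)** Every invariant probability measure on $J$ has Lyapunov exponent at least $\chi$ [PRS1]. For $t>0$, there is at most one ergodic equilibrium state of $-t\log|Df|$ with positive exponent [Do].

**Lemma 2.1.** *Fix $r\le r_0$. For branches $g$ on discs $B(x,r)$ with $x\in J$, we have $|Dg(x)|\to0$ uniformly as $|g|\to\infty$. Moreover $|Dg(x)|\le Ce^{-\chi|g|}$.*

*Proof.* Let $n=|g|$. By (K), $f^n$ maps $B(g(x),cr|Dg(x)|)$ into $B(x,r)$, which does not contain $J$. The first claim follows from (E).

Take $M$ from (E) for $s=r/4$, and $y\in B(x,r/4)$ with $f^M(y)=g(x)$. For large $n$, the component $W\ni y$ of $f^{-M}(g(B(x,r/2)))$ is a small topological disc, compactly contained in $B(x,r/2)$. The proper map $f^{n+M}:W\to B(x,r/2)$ is univalent or polynomial-like, so it has a repelling cycle. Therefore
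$$e^{(n+M)\chi}\le\sup_W|Df^{n+M}|\le C/|Dg(x)|.\qquad∎$$

Call $j\ge1$ an *$r$-good time* for $y\in J$ if some branch of length $j$ on $B(f^j(y),r)$ sends $f^j(y)$ to $y$.

**Lemma 2.2.** *For each $\varepsilon>0$ there are $r\in(0,r_0]$ and $\beta,C>0$ such that, for all $x\in J$ and $n\geq1$, at most $Ce^{\varepsilon n}$ points of $f^{-n}(x)$ have fewer than $\beta n$ $r$-good times in $[1,n]$.*

*Proof.* Write $y_j=f^j(y)$. We move from $j=n$ down to $j=0$ in steps.

If $j$ is good, step to $j-1$. Given $y_j$, there are at most $d$ choices of $y_{j-1}$.

If $j$ is bad, let $k\le j$ be least such that no branch of length $k$ on $B(y_j,r)$ sends $y_j$ to $y_{j-k}$, and step to $j-k$. The component of $f^{-k}(B(y_j,r))$ containing $y_{j-k}$ contains a critical point $c$ of $f$. The preceding branch, of length $k-1$, has $f(c)$ in its image, so it is determined by $c$. Given $y_j$ and $k$, there are thus at most $2d^2$ choices of $y_{j-k}$.

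Fix $L$, and call a bad step *short* if $k\le L$. As $r\to0$, the endpoint of a short step is uniformly close to a critical point in $J$. Among $2d-1$ consecutive short steps, two would end near the same critical point, at times differing by at most $2dL$. This is impossible for small $r$, since no critical point in $J$ is periodic.

There are fewer than $\beta n$ good steps, and at most $n/L$ bad steps that are not short. So there are at most $s_n=2d(\beta n+n/L+1)$ steps in all. The number of points $y$ is at most $\sum_{s\le s_n}\binom ns(4d^2)^s$. This is $O(e^{\varepsilon n})$ if $L$ is large and $\beta$ is small. ∎

## 3. An inducing scheme for every rational map

Choose a repelling cycle $O$ of period at least $3$, disjoint from $\mathrm{PC}$, and a point $x_0\in f^{-1}(O)\setminus O$. Then $x_0\notin\mathrm{PC}$, and its forward orbit contains no critical point.

**Lemma 3.1.** *For all small $R>0$ the following holds. If $g$ is a branch of positive length on $B(x_0,R)$ and $g(B(x_0,R/2))$ meets $B(x_0,R/2)$, then $|Dg|\le1/100$ on $B(x_0,R/2)$.*

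*Proof.* Suppose this fails for arbitrarily small $R$. Put $n=|g|$, $y=g(x_0)\in J$ and $\sigma=R|Dg(x_0)|$. By (K), $\sigma\ge cR$, and the image of $g$ contains a disc $\Delta=B(y,c\sigma)\subset B(x_0,C\sigma)$. Since $f^n(\Delta)\subset B(x_0,R)$, (E) shows that $\sigma\to0$ as $R\to0$.

There is $s>0$ such that $\operatorname{dist}(f^i(x_0),x_0)>2s$ for all $i\ge1$, and such that for each $i\geq0$ a branch $\gamma_i$ of length $i$ on $B(f^i(x_0),2s)$ sends $f^i(x_0)$ to $x_0$. Let $k$ be maximal with
$$B(x_0,C\sigma)\subset\gamma_i(B(f^i(x_0),s))\quad\text{for all }i\le k.$$
Then $n>k$, since $f^n(y)=x_0$. Maximality and (K) give $|Df^k(x_0)|\asymp1/\sigma$. Hence $f^k(\Delta)$ contains a disc centred in $J$ whose radius is bounded below. By (E), $\operatorname{diam}f^n(\Delta)$ is bounded below, a contradiction. ∎

Fix a small $r_1\leq r_0/32$, and write $B_s=B(x_0,sr_1)$ and $U=B_8$. We require that Lemma 3.1 hold for $R\le8r_1$, and that all $d^3$ branches of length $3$ exist on $B_{16}$.

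**Lemma 3.2.** *For each open set $W$ meeting $J$, there are arbitrarily long branches $b$ on $B_{16}$ with $b(U)\subset W$.*

*Proof.* Let $N_n$ be the number of branches of length $n$ on $B_{16}$. At most $2d-2$ of their images contain a critical value of $f$. Hence $N_{n+1}-2d\ge d(N_n-2d)$. As $N_3>2d$, we get $N_n\to\infty$.

Take an open $W'\Subset W$ meeting $J$, and $M$ with $f^M(W')\supset J$. For large $n$, some branch of length $n$ has no critical value of $f^M$ in its image. Follow it by a branch of length $M$ so that $x_0$ is sent into $W'$. Lemma 2.1 and (K) finish the proof. ∎

**Lemma 3.3.** *There is a connected open set $V$ with $B_1\subset V\subset B_2$ such that every branch $\gamma$ on $U$ satisfies $\gamma(V)\subset V$ or $\gamma(V)\cap V=\emptyset$.*

*Proof.* Let $\mathcal C$ consist of the branches on $B_4$ of the form $g_0\circ\dots\circ g_k$, where $k\geq0$, all $g_i$ are branches on $U$, and $g_i(B_4)\subset B_4$ for $i\ge1$. The identity is allowed. If $g\in\mathcal C$ and $|g|\ge1$, then $f\circ g\in\mathcal C$.

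Let $V_n$ be the component containing $B_1$ of $\bigcup\{g(B_1):g\in\mathcal C,\ |g|\le n\}$. We prove $V_n\subset B_2$ by induction. Let $Y$ be a component of $\bigcup\{g(B_1):g\in\mathcal C,\ 1\le|g|\le n\}$ that meets $B_1$. Among the branches contributing to $Y$, let $g$ have the least length $k$.

The set $f^k(Y)$ is connected and contains $B_1$, so $f^k(Y)\subset V_{n-k}\subset B_2$. Thus $Y\subset g(B_2)$. Lemma 3.1 with $R=4r_1$ gives $\operatorname{diam}Y\le r_1/25$. So $Y\subset B_2$, and the induction is complete.

Put $V=\bigcup V_n$. This is a component of $\bigcup_{g\in\mathcal C}g(B_1)$. If $g=g_0\circ\dots\circ g_k$ contributes to $V$, then $g_0(B_4)$ meets $B_2$. Lemma 3.1 with $R=8r_1$ gives $g_0(B_4)\subset B_4$. Hence $\gamma\circ g\in\mathcal C$ for every branch $\gamma$ on $U$. So $\gamma(V)$ is a connected subset of the same union, and the claim follows. ∎

Let $S$ be the set of branches $\gamma$ of positive length on $U$ with $\gamma(V)\subset V$. Each satisfies $|D\gamma|\le1/100$ on $B_4$ and $\gamma(B_4)\subset B_{5/2}$.

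Let $A\subset S$ consist of the elements that are not, on $B_4$, compositions of two elements of $S$. By induction on length, every element of $S$ is a composition of elements of $A$ on $B_4$. Moreover,

$$\text{the sets }a(V),\ a\in A,\text{ are pairwise disjoint.}\tag{1}$$

Indeed, suppose $a(V)$ meets $a'(V)$ and $|a|<|a'|$. Then $\gamma=f^{|a|}\circ a'$ belongs to $S$ by Lemma 3.3, and $a'=a\circ\gamma$. This contradicts $a'\in A$. The case of equal lengths is immediate.

**Proposition 3.4.** *If $t>0$ and $P(t)+t\chi>0$, there are $C,c>0$ such that for all $n$,*
$$\sum_{a\in A,\ |a|=n}|Da(x_0)|^te^{-nP(t)}\le Ce^{-cn}.$$

*Proof.* Apply Lemma 2.2 with $\varepsilon<P(t)+t\chi$. By Lemma 2.1, those $a$ for which $a(x_0)$ has fewer than $\beta n$ good times in $[1,n]$ contribute $O(e^{(\varepsilon-t\chi-P(t))n})$.

Let $A'$ be the set of remaining $a$ of length $n$, and let $E=\{a(x_0):a\in A'\}$. Let $m$ be the conformal measure. By (K), it suffices to show that $\sum_{A'}m(a(B_1))$ is exponentially small. All constants below are independent of $n$.

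*Cells and holes.* Choose a finite set $Z\subset J$ such that the discs $B(z,r/100)$ cover $J$. By Lemma 3.2, choose branches $b_z$ with $b_z(U)\subset B(z,r/100)$. Let $0<\varsigma<r/100$ be smaller than each distance from $b_z(B_{1/2})$ to the complement of $b_z(B_1)$.

By Lemma 2.1, choose $N>\max|b_z|$ such that the following sets have diameter less than $\varsigma$:

- the image of $B(z,r/4)$ under any branch on $B(z,r/2)$ of length at least $N$;
- the image of $B_1$ under any branch on $U$ of length at least $N$.

A *cell* is a pair $Q=(z,g)$, where $z\in Z$, $g$ is a branch on $B(z,r/2)$ with $1\le|g|\le n-N$, and $W_Q=g(B(z,r/50))$ meets $E$. Put
$$H_Q=g(b_z(B_{1/2}))\ \subset\ W_Q\ \subset\ \widehat W_Q=g(B(z,r/4)).$$
We call $H_Q$ the *hole* of $Q$. By (K) and the full support of $m$,
$$m(\widehat W_Q)\le Cm(H_Q).\tag{2}$$
We also have
$$g(b_z(B_1))\cap E=\emptyset.\tag{3}$$
Otherwise $g\circ b_z\in S$ by Lemma 3.3. Its first factor $a'\in A$ has length less than $n$, and $a'(V)$ meets $E$. This contradicts (1).

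*Packing.* Write $Q\prec Q'=(z',g')$ if $|g'|\ge|g|+N$ and $W_Q\cap W_{Q'}\ne\emptyset$. In that case $f^{|g|}(\widehat W_{Q'})$ has diameter less than $\varsigma$, so $\widehat W_{Q'}\subset\widehat W_Q$.

In addition $H_Q\cap H_{Q'}=\emptyset$. Otherwise the same diameter bound gives $\widehat W_{Q'}\subset g(b_z(B_1))$, contrary to (3).

So the lengths of cells whose holes share a point differ by less than $N$. Each point therefore lies in at most $N\cdot\#Z$ holes. Together with (2), this gives a constant $C_1$ such that
$$\sum_Qm(W_Q)\le C_1,\qquad\sum_{Q'\succ Q}m(W_{Q'})\le C_1m(W_Q).$$
Consequently
$$\sum_{Q_1\prec\dots\prec Q_k}m(W_{Q_k})\le C_1^k.\tag{4}$$

*Counting chains.* Let $a\in A'$, and let $j\le n-N$ be a good time for $a(x_0)$. Choose $z\in Z$ within $r/100$ of $f^j(a(x_0))$, and restrict the good branch to $B(z,r/2)$. This gives a cell $Q$ of length $j$. Since $f^j(a(B_1))$ has diameter less than $\varsigma$, we have $a(B_1)\subset W_Q$.

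For large $n$, at least $q=\lceil\beta n/N\rceil-1$ of these times lie in one residue class modulo $N$. Any $k$ of them give a chain. By (1) and (4),
$$\binom qk\sum_{a\in A'}m(a(B_1))\le C_1^k\qquad(k\ge0).$$
Multiplying by $(2C_1)^{-k}$ and summing over $k$ gives
$$\sum_{a\in A'}m(a(B_1))\le2\Big(1+\frac1{2C_1}\Big)^{-q}.\qquad∎$$

## 4. Proof of Theorem B

Fix $\lambda_0$, and write $f=f_{\lambda_0}$ and $h_\lambda=h_{\lambda_0,\lambda}$. Let $\Lambda$ be a small ball about $\lambda_0$, which we shrink finitely many times.

### 4.1. Moving the scheme

The map $h_\lambda$ preserves the critical points in the Julia set and their multiplicities, because local degrees there are determined by $f|_J$. So the Fatou critical points of $f_\lambda$ are close to those of $f$.

By the classification of Fatou components, a Fatou orbit can accumulate on $J$ only at a parabolic cycle, hence not at $x_0$. In a stable family, critical orbits depend equicontinuously on the parameter [Mc1, Theorem 4.2]. We may thus choose $r_1$ and $\Lambda$ so that, for $\lambda\in\Lambda$, the disc $B_{32}$ misses $h_\lambda(O)$ and all Fatou critical orbits of $f_\lambda$.

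Over a smaller ball, a holomorphic motion extends to the whole sphere [BR, Mi]. Let $H_\lambda$ extend $h_\lambda$, with $\operatorname{dist}(H_\lambda,\mathrm{id})<r_1/10$ on $\Lambda$.

Let $W$ be $U$ or $B_{16}$, and let $C_n$ be the set of critical values of $f^n$ in $W$. The critical values of $f_\lambda^n$ in $H_\lambda(W)$ are exactly $H_\lambda(C_n)$. Therefore $(\lambda,z)\mapsto(\lambda,f^n_\lambda(z))$ is an unbranched covering over
$$\{(\lambda,H_\lambda(z)):\lambda\in\Lambda,\ z\in W\setminus C_n\}\cong\Lambda\times(W\setminus C_n).$$
As $\Lambda$ is contractible, a section over one slice extends uniquely to the whole set. It is holomorphic, and it extends across the removed graphs by Riemann's theorem.

We obtain a *bijection* $g\mapsto g_\lambda$ from branches of $f$ on $W$ to branches of $f_\lambda$ on $H_\lambda(W)$. The map $g_\lambda(z)$ is holomorphic in $(\lambda,z)$, and $g_\lambda\circ h_\lambda=h_\lambda\circ g$ on $W\cap J$.

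Rotate the sphere so that $x_0=0$. The maps $\gamma_\lambda(z)$, $\gamma\in S$, are defined on $\Lambda\times B_7$ and omit $h_\lambda(O)$. They form a normal family. After shrinking $\Lambda$,
$$\gamma_\lambda(B_4)\subset B_3,\qquad|\gamma_\lambda'|\le\tfrac12\text{ on }B_4\qquad(\gamma\in S,\ \lambda\in\Lambda).$$
By uniqueness of continuation, factorizations into elements of $A$ persist on $\Lambda$.

### 4.2. Symbolic dynamics

Let $\sigma$ be the shift on $\Sigma=A^{\mathbb N}$. Give $\Sigma$ the metric $2^{-k}$, where $k$ is the length of the common prefix. Define
$$\pi_\lambda(\omega)=\lim_k(\omega_1)_\lambda\circ\dots\circ(\omega_k)_\lambda(0),$$
$$\tau(\omega)=|\omega_1|,\qquad\ell_\lambda(\omega)=-\log|(\omega_1)_\lambda'(\pi_\lambda(\sigma\omega))|.$$
Then $\pi_\lambda=h_\lambda\circ\pi_{\lambda_0}$ and $\log2\le\ell_\lambda\le C\tau$.

Let $\mathcal E$ be the Banach space of real functions on $\Sigma$ with norm
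$$\|\psi\|=\sup|\psi|/\tau+\sup_{a\in A}\operatorname{Lip}(\psi|_{[a]}).$$
By Koebe's theorem, the functions $\ell_\lambda$ are bounded in $\mathcal E$. For each $\omega$, the function $\lambda\mapsto\ell_\lambda(\omega)$ is pluriharmonic. Its Taylor coefficients are given by integrals over a torus, so they satisfy Cauchy estimates in the norm of $\mathcal E$. Thus $\lambda\mapsto\ell_\lambda\in\mathcal E$ is real-analytic.

Write $S_k$ for Birkhoff sums, and let $\mathcal P(\varphi)=\lim_k\frac1k\log\sum_{w\in A^k}\sup_{[w]}e^{S_k\varphi}$. Consider the open set of $\varphi\in\mathcal E$ such that
$$\sum_{a\in A}e^{c|a|}\sup_{[a]}e^\varphi<\infty\quad\text{for some }c>0.\tag{5}$$
For such $\varphi$ we use the standard theory of full shifts [MU, Chapter 2].

There is a unique invariant Gibbs measure $\mu$, with $\mu[w]\asymp\exp(S_k\varphi-k\mathcal P(\varphi))$ on each cylinder $[w]$, $w\in A^k$. It is ergodic, $\tau$ has an exponential moment, and $h(\mu)+\int\varphi\,d\mu=\mathcal P(\varphi)$. The transfer operator $\mathcal L_\varphi u(\omega)=\sum_ae^{\varphi(a\omega)}u(a\omega)$ has a spectral gap on bounded Lipschitz functions, with simple leading eigenvalue $e^{\mathcal P(\varphi)}$.

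By (5), the series for $\mathcal L_{\varphi+\psi}$ converges in operator norm, uniformly for small complex $\psi$. So $\mathcal P$ is real-analytic near $\varphi$, and the usual formulas hold:
$$D\mathcal P(\psi)=\int\psi\,d\mu,\qquad D^2\mathcal P(\psi,\psi)=\operatorname{Var}_\mu(\psi),$$
where $\operatorname{Var}$ is the asymptotic variance. We also need the following criterion for $\psi\in\mathcal E$:

$$\textstyle\int\psi\,d\mu=0\text{ and }\operatorname{Var}_\mu(\psi)=0\iff\psi\text{ sums to zero on every periodic orbit.}\tag{6}$$

If the periodic sums vanish, then $S_k\psi$ is uniformly bounded, which gives the left side. For the converse, let $\widehat{\mathcal L}$ be the normalized transfer operator and put $u=\sum_{k\ge1}\widehat{\mathcal L}^k\psi$. The continuous function $\tilde\psi=\psi+u-u\circ\sigma$ satisfies $\widehat{\mathcal L}\tilde\psi=0$, so $\operatorname{Var}_\mu(\psi)=\int\tilde\psi^2d\mu$. If this vanishes, then $\tilde\psi\equiv0$.

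### 4.3. The scheme carries the full pressure

Put $\Phi(t,p,\lambda)=\mathcal P(-t\ell_\lambda-p\tau)\in(-\infty,\infty]$.

**Lemma 4.1.** *Let $t>0$ and $\lambda\in\Lambda$.*

*(i) $\Phi(t,P(t,\lambda),\lambda)\le0$.*

*(ii) If $-t\chi(\lambda)<p<P(t,\lambda)$, then $\Phi(t,p,\lambda)\ge0$.*

*Proof.* (i) Identify a word $w\in A^k$ with the corresponding composition of branches. By (1), the sets $w_\lambda(h_\lambda(B_1\cap J))$, $w\in A^k$, are disjoint. The conformal measure of $f_\lambda$ gives each of them mass at least $c|w_\lambda'(0)|^te^{-|w|P(t,\lambda)}$. So the partition sums are bounded in $k$.

(ii) By (P), $f_\lambda$ has a uniformly expanding invariant compact set with pressure greater than $p$. Take $(n,\varepsilon)$-separated subsets of it whose weighted sums grow faster than $e^{np}$. Uniform expansion gives branches along these orbits on discs of a fixed radius. If the radius is small, separated orbits ending in the same disc give distinct branches. By the pigeonhole principle and (K), there are $x\in J_\lambda$ and a small $s>0$ such that, for infinitely many $n$,
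$$\sum_g|Dg(x)|^t\ge e^{np}.$$
The sum is over the branches of $f_\lambda$ of length $n$ on $B(x,2s)$.

Choose $M$ with $f_\lambda^M(h_\lambda(B_1\cap J))=J_\lambda$. Discard those $g$ whose image contains a critical value of $f_\lambda^M$. Their number is bounded, so by Lemma 2.1 they contribute $O(e^{-nt\chi(\lambda)})=o(e^{np})$.

By Lemma 3.2, there are arbitrarily long branches $b$ on $B_{16}$ with $b_\lambda(h_\lambda(x_0))\in B(x,s/2)$. The branch $b_\lambda$ is defined on $B(h_\lambda(x_0),15r_1)$, while $H_\lambda(U)\subset B(h_\lambda(x_0),9r_1)$. By Lemma 2.1 for $f_\lambda$, we can fix $b$ with $b_\lambda(H_\lambda(U))\subset B(x,s)$.

For each remaining $g$, choose a branch $e$ of length $M$ on the image of $g$ such that $e\circ g\circ b_\lambda$ sends $h_\lambda(x_0)$ into $h_\lambda(B_1\cap J)$. By §4.1 and Lemma 3.3, this composition equals $\gamma_\lambda$ for some $\gamma\in S$. Distinct $g$ give distinct $\gamma$, and $|\gamma_\lambda'(0)|\ge c|Dg(x)|$. Hence
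$$\sum_{\gamma\in S}|\gamma_\lambda'(0)|^te^{-p|\gamma|}=\infty.$$
Every $\gamma\in S$ is a word in $A$, so this series would converge if $\Phi(t,p,\lambda)<0$. ∎

Now let $(t_0,\lambda_0)\in\mathcal D$ and $p_0=P(t_0,\lambda_0)$. By Proposition 3.4, the potential $-t_0\ell_{\lambda_0}-p_0\tau$ satisfies (5). So $\Phi$ is analytic near $(t_0,p_0,\lambda_0)$, and it vanishes at that point by Lemma 4.1. Since $\partial_p\Phi=-\int\tau\,d\mu<0$, the equation $\Phi=0$ has a local analytic solution $p(t,\lambda)$.

Near $(t_0,\lambda_0)$, part (i) and the continuity of $\chi$ give
$$P(t,\lambda)\ge p(t,\lambda)>-t\chi(\lambda).$$
Part (ii) then gives $P=p$. Thus $\mathcal D$ is open, $P$ is analytic on it, and $\partial_tP=-\int\ell_\lambda\,d\mu/\int\tau\,d\mu<0$.

### 4.4. Equilibrium states

Let $\mu$ be the Gibbs measure of $-t\ell_\lambda-P(t,\lambda)\tau$. Let $\nu$ be the image of the normalized tower measure over $\mu$ under the map
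$$(\omega,i)\mapsto f^i_\lambda(\pi_\lambda(\omega)),\qquad0\le i<\tau(\omega).$$

By Lemma 3.2, some word $w$ satisfies $w(B_4)\subset B_1$. It occurs infinitely often in almost every $\omega$. For such $\omega$, we have $\pi_{\lambda_0}(\sigma^k\omega)\in\omega_{k+1}(V)$ for all $k$. By (1), $\pi_\lambda$ is injective on these sequences. So the tower map is countable-to-one almost everywhere, and it preserves entropy.

Abramov's formula and the chain rule give, for all $\lambda'\in\Lambda$,
$$h(\nu)=\frac{h(\mu)}{\int\tau\,d\mu},\qquad\int\log|Df_{\lambda'}|\circ h_{\lambda,\lambda'}\,d\nu=\frac{\int\ell_{\lambda'}\,d\mu}{\int\tau\,d\mu}.\tag{7}$$
(The spherical and Euclidean logarithmic derivatives of the induced map differ by a bounded coboundary.) As $\Phi=0$, the measure $\nu$ is an equilibrium state.

Any ergodic equilibrium state has entropy at least $P+t\chi>0$. By Ruelle's inequality it has positive exponent. Uniqueness follows from (U) and ergodic decomposition. This proves Theorem B. ∎

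## 5. Proof of Theorem C

Let $f_\varepsilon$ be a holomorphic curve with $f_0=f$ and derivative $v$. A dot denotes $\partial_\varepsilon|_{\varepsilon=0}$. The hypothesis of (a) implies that of (b), with $K=0$. Call a repelling cycle *regular* if it misses $\mathrm{PC}$ and satisfies the hypothesis under consideration. All but finitely many repelling cycles are regular.

If $J$ lies in a circle, normalize that circle to be $\mathbb R\cup\{\infty\}$, and write $v=v_1+iv_2$ with $v_1,v_2$ real. Then $\rho_p$ and $\alpha_p(v_j)$ are real, so
$$\operatorname{Re}\alpha_p(v)=\alpha_p(v_1).\tag{8}$$
Since $\alpha_p$ vanishes on trivial vectors, the converse in (b) follows.

Until §5.4, assume that $f$ is not conjugate to $z^{\pm d}$ or $\pm T_d$.

### 5.1. Homoclinic germs

Let $o$ be a point of a regular cycle, fixed by $F=f^k$ with multiplier $\rho$. Put $\alpha=\dot\rho/\rho$. Let $\Psi_\varepsilon:\mathbb C\to\widehat{\mathbb C}$ be Poincaré functions, holomorphic in $\varepsilon$ and locally injective at $0$:
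$$\Psi_\varepsilon(0)=o_\varepsilon,\qquad F_\varepsilon\circ\Psi_\varepsilon(z)=\Psi_\varepsilon(\rho_\varepsilon z).$$
The critical values of $\Psi=\Psi_0$ lie in $\mathrm{PC}$. So each $w\ne0$ in the infinite set $\Psi^{-1}(o)$ determines a germ $g_\varepsilon$ at $0$ with $\Psi_\varepsilon\circ g_\varepsilon=\Psi_\varepsilon$ and $g_0(0)=w$. We call these *deck germs*. If $g_1,g_2$ are deck germs, then for large $n$ so is
$$z\mapsto\rho^ng_1(\rho^{-n}g_2(z)).\tag{9}$$

Some deck germ is not affine. Otherwise the group of affine maps preserving $\Psi$ is infinite. If this group had no nontrivial translation, it would be abelian with a common fixed point, hence finite. So $\Psi$ would be periodic. By Ritt's theorem [Ri], only power, Chebyshev and Lattès maps have a periodic Poincaré function. A map belongs to these classes if one of its iterates does, so this is excluded.

Applying (9) with $g_1=g_2$ if necessary, we obtain a deck germ with $g''(0)\ne0$.

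For any deck germ, let $z_\varepsilon(u)$ be the small solution of $z=ug_\varepsilon(z)$, and put $\Theta_\varepsilon(u)=\log g_\varepsilon'(z_\varepsilon(u))$. Then
$$\Theta'(0)=g(0)g''(0)/g'(0).$$
Let $u_n=\rho^{-n}$. The point $\Psi(z(u_n))$ is fixed by $F^n$, with multiplier $\rho_n=\rho^ne^{-\Theta(u_n)}$. These points differ from $o$ and converge to it, so their cycles are regular for large $n$. Differentiating in $\varepsilon$ gives
$$\dot\rho_n/\rho_n=n\alpha-\dot\Theta(u_n)+n\alpha u_n\Theta'(u_n).\tag{10}$$

### 5.2. Proof of (a)

Take $k$ even. Here $\alpha=0$, so (10) gives $\dot\Theta(u_n)=0$ for large $n$. Hence $\dot\Theta\equiv0$.

*Step 1: the deck germs can be made constant to first order.* From $z=ug(z)$ we get $\dot z=z\dot g/(g-zg')$. So $\dot\Theta=0$ reads
$$\dot g'(g-zg')+zg''\dot g=0.$$
Hence $\dot g=c_g(g-zg')$ for a constant $c_g$.

Replacing $\Psi_\varepsilon(z)$ by $\Psi_\varepsilon(e^{b\varepsilon}z)$ subtracts $b$ from every $c_g$. We may therefore assume $\dot g_1=0$ for one non-affine germ $g_1$.

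Suppose that another germ $g_2$, with $g_2(0)=w$, has constant $c\ne0$. Let $c_n$ be the constant of the germ (9), and put $R=g_1/g_1'$. Differentiating (9) in $\varepsilon$ gives
$$c(g_2-zg_2')=c_n\big(\rho^nR(\rho^{-n}g_2)-zg_2'\big).\tag{11}$$
Setting $z=0$ shows that $c_n\neq0$ and $c_n\rho^n\to cw/R(0)$. Letting $n\to\infty$ in (11) then gives $g_2-zg_2'=w$.

Now (11) says that $\rho^nR(\rho^{-n}y)-y$ is constant for $y$ near $w$. Thus $R'=1$. But $R'=1-g_1g_1''/(g_1')^2$, so $g_1$ is affine, a contradiction. Therefore $\dot g=0$ for every deck germ.

*Step 2: $Y=\dot\Psi$ descends to the sphere.* Regard $Y(z)$ as a tangent vector at $\Psi(z)$. We have
$$Y\circ g=Y,\qquad Y(\rho z)=\dot F(\Psi(z))+DF\cdot Y(z).\tag{12}$$
By the first identity, the germ $Y\circ\phi$ is the same for all local inverses $\phi$ of $\Psi$ at $o$. By iterating the second, the same holds at every point $x$ with $F^n(x)=o$, because $DF^n(x)\ne0$. Such points are dense in $J$.

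Let $D$ be a small disc about $o$ carrying the inverse $\phi_0$ with $\phi_0(o)=0$. Put $X=Y\circ\phi_0$ on $D$.

Let $\Delta$ be a component of $\Psi^{-1}(D)$. We claim that $\Psi(\Delta)$ meets $J$. The set $J\cap D$ has positive dimension, so it contains a non-polar compact set. Let $u$ be the equilibrium Green potential of that set in $D$. It is bounded and positive, harmonic off the set, and tends to zero on $\partial D$. If $\Psi(\Delta)$ missed $J$, the function equal to $u\circ\Psi$ on $\Delta$ and to $0$ elsewhere would be bounded, nonconstant and subharmonic on $\mathbb C$. This is impossible, which proves the claim.

So the open set $\Psi(\Delta)$ contains an iterated preimage of $o$. By the identity theorem, $Y=X\circ\Psi$ on $\Delta$, and hence on all of $\Psi^{-1}(D)$.

Gross's star theorem [Ne] states that a local inverse of a meromorphic function on $\mathbb C$ continues analytically along almost every ray from its centre. Given two local inverses $\phi_1,\phi_2$ at any point, continue both along a common ray into $D$. This shows that $Y\circ\phi_1=Y\circ\phi_2$.

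By continuity and openness of $\Psi$, the map $Y$ is constant on every fibre of $\Psi$. So $X$ extends holomorphically to $\Psi(\mathbb C)$, and (12) gives
$$\dot F=X\circ F-DF\cdot X.\tag{13}$$

*Step 3: omitted points.* A point omitted by $\Psi$ is exceptional for $f$, so it is a totally ramified fixed point of $F$. In a Böttcher coordinate, $F(\zeta)=\zeta^N$. Write $X=\zeta\sum_{j\in\mathbb Z}\xi_j\zeta^j$.

Since $\dot F$ is holomorphic, (13) gives $\xi_j=N\xi_{Nj}$ for $j\le-2$. So $\xi_{N^ij}=N^{-i}\xi_j$. The Laurent series converges on a punctured disc, so its negative coefficients decay superexponentially. Hence $\xi_j=0$ for $j\le-2$, and $X$ is holomorphic on the sphere.

*Step 4: from $F$ to $f$* (compare [Ye]). Subtract $X\circ f-Df\cdot X$ from $v$, so that $\dot F=0$. Differentiating $F^n_\varepsilon\circ f_\varepsilon=f_\varepsilon\circ F^n_\varepsilon$ gives
$$DF^n(f(z))\,v(z)=v(F^n(z)).$$
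So $v$ vanishes at all repelling periodic points, and $v=0$. This proves (a).

### 5.3. Proof of (b)

Take $k$ to be the period of $o$, and take a deck germ with $\Theta'(0)\ne0$. The hypothesis and (10) give
$$n\operatorname{Re}\big(\alpha u_n\Theta'(u_n)\big)=\operatorname{Re}\big(\dot\Theta(u_n)-K\Theta(u_n)\big).$$
The left side tends to zero, so the right side is $O(|u_n|)$. Dividing by $n|u_n|$ yields
$$\operatorname{Re}\big(\alpha\,\Theta'(0)\,(|\rho|/\rho)^n\big)\to0.\tag{14}$$

**Case 1: $J\subset\mathbb R\cup\{\infty\}$.** By (8), we may apply (14) to $v_1$. Choose $\Psi$ real. The set $\Psi^{-1}(J)$ is invariant under division by $\rho$ and is real near $0$, so it lies in $\mathbb R$. Thus the deck germs are real, and so are $\alpha$, $\rho$ and $\Theta'(0)$.

Then (14) gives $\alpha_p(v_1)=0$ for every regular cycle. Hence $K=0$, and $v_1$ is trivial by (a). So $v\in\mathcal N_f$.

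**Case 2: $J$ lies in no circle.** Comparing consecutive terms in (14) shows that $\alpha_p(v)=0$ for every regular cycle with non-real multiplier.

We first show that such a cycle exists. By [EvS, Theorem 1], a non-Lattès map whose repelling multipliers are all real has its Julia set in a circle. So some repelling point $o$, possibly not regular, has a non-real multiplier $\rho$.

Take its Poincaré function and $w\ne0$ with $\Psi(w)=o$. Near $w$, write $R(z)=\phi_0(\Psi(z))=c(z-w)^j+\cdots$ with $c\neq0$. There are solutions $z_n\to w$ of $R(z)=\rho^{-n}z$. The points $\Psi(z_n)\ne o$ tend to $o$ and are fixed by $F^n$, with multipliers
$$M_n=z_nR'(z_n)/R(z_n)\sim jw/(z_n-w).$$
Thus $M_n^j\sim C\rho^n$ with $C\neq0$, and infinitely many $M_n$ are non-real. This gives a regular periodic point $p$ with $\rho_p\notin\mathbb R$. In particular $K=0$.

We next record a fact that is also used in Section 6. Let $q$ be a repelling periodic point, and let $L_q$ be the contracting inverse of its return map on a linearizing disc $D_q$. Let $\gamma$ be a branch near $q$ with $\gamma(q)\in D_q$. For large $n$, the map $L_q^n\circ\gamma$ has a fixed point tending to $q$. As a periodic point of $f$, it has multiplier
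$$\rho_q^nC_n,\qquad C_n\to C(\gamma)\ne0,\tag{15}$$
where $1/C(\gamma)$ is the derivative of $\gamma$ at $q$ in the linearizing coordinate. The convergence is uniform for maps near $f$. By Cauchy's estimate, the logarithmic derivative of this multiplier along $v$ is $n\alpha_q(v)+O(1)$.

Now let $q$ be regular with real multiplier. Since $p,q\notin\mathrm{PC}$, there are branches $e_1$ near $p$ and $e_2$ near $q$ with $e_1(p)\in D_q$ and $e_2(q)\in D_p$. For $\gamma_i=e_1\circ L_p^i\circ e_2$ we have $C(\gamma_{i+1})/C(\gamma_i)\to\rho_p$. So some $C(\gamma_i)$ is non-real.

For this $\gamma_i$ and large $n$, the cycles in (15) are regular and have non-real multipliers. Hence $n\alpha_q(v)+O(1)=0$, and $\alpha_q(v)=0$. By (a), $v$ is trivial.

### 5.4. Power and Chebyshev maps

These maps have Julia sets in circles. By (8), both (a) and (b) follow from this claim: *if $\alpha_p(v)=K\log|\rho_p|$ for all but finitely many $p$, then $K=0$ and $v$ is trivial.*

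Let $\tilde f(z)=\pm z^D$ with $|D|=d$. Under a perturbation $\tilde f\cdot(1+\varepsilon q)$, the logarithm of the multiplier of a cycle on the unit circle has derivative $D^{-1}\sum zq'(z)$, summed over the cycle.

Suppose that $q$ is a Laurent polynomial with exponents in $[-d,d]$, and that $zq'/D-K\log d$ sums to zero on all but finitely many of these cycles. Each periodic average is a limit of other periodic averages, so there are no exceptions. Livšic's theorem for expanding circle maps gives a continuous $u$ with
$$zq'/D-K\log d=u\circ\tilde f-u.$$
Integration over the circle gives $K=0$. Comparing Fourier coefficients gives $|\hat u(Dj)|=|\hat u(j)|$ for $|j|\ge2$, so these coefficients vanish. Integrating the equation for $q'$, we obtain
$$q=\xi\circ\tilde f-D\xi,\qquad\xi\in\operatorname{span}(z^{-1},1,z).\tag{16}$$

If $f=z^D$, then $v=fq$ with $q$ of this form. By (16), $v$ is trivial, with $X=z\xi$.

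Now let $f=\pm T_d$. Then $f\circ\pi=\pi\circ\tilde f$, where $\pi(z)=z+1/z$ and $D=d$. The vector $v$ is a polynomial of degree at most $2d$. Since $\{\pm2\}$ is invariant and $|f'(\pm2)|=d^2>1$, we can subtract a trivial vector to arrange $v(\pm2)=0$. Away from $\tilde f^{-1}(\{\pm1\})$, the perturbation lifts locally, with
$$q=\frac{v\circ\pi}{\tilde f-1/\tilde f}.$$
This function is regular at $\pm1$.

Suppose $q$ has a pole $z_*\in\mathbb C^*$. Then $z_*\ne\pm1$ and $\tilde f(z_*)=\pm1$. Choose a backward orbit of $z_*$ converging to the cycle on which $z_*$ lands. The resulting homoclinic orbit contains no other pole. Closing it gives cycles of large period $n$, with one point within $O(d^{-n})$ of $z_*$ and all other points a definite distance from the poles. On these cycles, $|\sum zq'|\ge cd^{2n}-O(n)$. This contradicts the hypothesis.

So $q$ is a Laurent polynomial with exponents in $[-d,d]$. Hence $K=0$ and (16) holds. As $q(1/z)=-q(z)$, we may take $\xi=c(z-1/z)$. Then $v$ is trivial, with $X(x)=c(x^2-4)$. This proves Theorem C. ∎

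## 6. Proof of Theorem A

**Part (1).** The function $P(\cdot,\lambda)$ is continuous and non-increasing. We have $P(0,\lambda)=\log d$, and $P(2,\lambda)\le0$ by Ruelle's inequality. For admissible $\eta$, every solution of $P=\eta$ lies in $\mathcal D$. By Theorem B, $\delta$ is well defined and analytic, and $\nu_\lambda$ exists and is unique.

Use the scheme of Section 4 near a given $\lambda_0$. Put $\varphi_\lambda=-\delta(\lambda)\ell_\lambda-\eta\tau$, and let $\mu_\lambda$ be its Gibbs measure. Then $\mathcal P(\varphi_\lambda)=0$. By (7),
$$G_\lambda(\lambda')=-\eta-\frac{\int\varphi_{\lambda'}\,d\mu_\lambda}{\int\tau\,d\mu_\lambda}.$$
Differentiating $\mathcal P(\varphi_\lambda)=0$ along a real direction $v$, once and twice, gives
$$\int\partial_v\varphi\,d\mu_\lambda=0,\qquad\int\partial_v^2\varphi\,d\mu_\lambda+\operatorname{Var}_{\mu_\lambda}(\partial_v\varphi)=0.$$
So $\lambda$ is a critical point of $G_\lambda$, and
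$$\|v\|_G^2=\frac{\operatorname{Var}_{\mu_\lambda}(\partial_v\varphi)}{\int\tau\,d\mu_\lambda}=\frac{D^2\mathcal P_{\varphi_\lambda}(\partial_v\varphi,\partial_v\varphi)}{D\mathcal P_{\varphi_\lambda}(\tau)}.\tag{17}$$
This expression is nonnegative and real-analytic.

**Part (2).** We may take $\lambda=\lambda_0$. The periodic sums of $\ell_\lambda$ are the numbers $\log|\rho|$ for the corresponding periodic points of $f_\lambda$.

Suppose $\|v\|_G=0$. By (6) and (17), $\partial_v(\delta\log|\rho|)=0$ for the fixed point of every element of $S$.

Let $q\notin\mathrm{PC}$ be a repelling periodic point. After shrinking $D_q$, there is a branch $e$ with $e(D_q)\subset B_1$. Lemma 3.2 gives a branch $b$ with $b(U)\subset D_q$. Then $e\circ L_q^n\circ b\in S$, and its fixed point lies on the same cycle as that of $L_q^n\circ b\circ e$. By (15),
$$n\,\partial_v(\delta\log|\rho_q|)+O(1)=0.$$
So the hypothesis of Theorem C(b) holds with $K=-\partial_v\delta/\delta$. Hence $\partial_vf_\lambda\in\mathcal N_f$.

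Conversely, suppose $\partial_vf_\lambda\in\mathcal N_f$. Then all periodic sums of $\partial_v\ell$ vanish. By (6), $\partial_v\ell$ has zero mean and zero variance. The identity $\int\partial_v\varphi\,d\mu_\lambda=0$ then gives $\partial_v\delta=0$. So $\partial_v\varphi=-\delta\,\partial_v\ell$, and $\|v\|_G=0$.

**Part (3).** Each fibre is an analytic set. A non-discrete fibre contains a nonconstant smooth arc, which has length zero by (2).

Assume now that the fibres are discrete. For each finite word $w$, the function
$$F_w(\lambda)=\mu_\lambda[w]=D\mathcal P_{\varphi_\lambda}(1_{[w]})$$
is real-analytic near $\lambda_0$. By the Cauchy–Schwarz inequality for $D^2\mathcal P$ and by (17),
$$|\partial_vF_w|=|D^2\mathcal P_{\varphi_\lambda}(1_{[w]},\partial_v\varphi)|\le C_w\|v\|_G\tag{18}$$
on a fixed compact neighbourhood of $\lambda_0$.

All the $F_w$ extend holomorphically to one complexified neighbourhood. Therefore
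$$\mathcal Z=\{\lambda:F_w(\lambda)=F_w(\lambda_0)\text{ for all }w\}$$
is a real-analytic set. We claim that $\lambda_0$ is isolated in it.

If not, the curve selection lemma gives a nonconstant analytic arc $\lambda(s)$ in $\mathcal Z$. The measure $\mu_{\lambda(s)}$ is constant. By the Gibbs property, so are the periodic sums of $\varphi_{\lambda(s)}$. By (6) and part (2), the vector $v_s=\frac d{ds}f_{\lambda(s)}$ lies in $\mathcal N_{f_{\lambda(s)}}$. In particular, every $\alpha_p(v_s)$ is purely imaginary.

If some $v_s$ is nontrivial, this remains true on an interval of $s$. On that interval the Julia sets lie in circles, so all repelling multipliers are real. Then $\alpha_p(v_s)$ is also real, hence zero. This contradicts Theorem C(a).

Thus every $v_s$ is trivial. Integrating the corresponding vector fields shows that the maps $f_{\lambda(s)}$ are all Möbius conjugate. This contradicts discreteness and proves the claim.

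Let $\mathcal B$ be an arbitrarily small closed ball about $\lambda_0$ with $\mathcal B\cap\mathcal Z=\{\lambda_0\}$. By compactness, there are finitely many words $w_i$ and $c>0$ such that
$$\max_i|F_{w_i}-F_{w_i}(\lambda_0)|\ge c\quad\text{on }\partial\mathcal B.$$
By (18), every path from $\lambda_0$ that leaves $\mathcal B$ has length at least $c/\max_iC_{w_i}$. On the other hand, $d_G$ is locally bounded by a multiple of the Euclidean distance. So $d_G$ is a distance inducing the topology of $\Omega$.

**Part (4).** By (7), the function $G_\lambda/\delta$ is pluriharmonic. Take its Laplacian at $\lambda$ along the complex line in direction $v$. Since $dG_\lambda=0$ at $\lambda$, we obtain
$$\Delta(-1/\delta)=\frac{\|v\|_G^2+\|iv\|_G^2}{\delta(\lambda)\,G_\lambda(\lambda)}\ge0.$$
If this vanishes, then (2) shows that both the real and imaginary parts of every $\alpha_p(\partial_vf_\lambda)$ vanish. By Theorem C(a), $\partial_vf_\lambda$ is trivial. ∎
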